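\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\eps}{\varepsilon}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{Wave operators for quantum walks on 1D lattice\\ under $l^2$ perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
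\maketitle

\begin{abstract}
We study quantum walks on $\Z$ whose coin differs from a constant coin by a square summable sequence.
We prove that modified wave operators exist and map onto the absolutely continuous subspace, and we deduce the weak limit theorem on that subspace.
The modifier multiplies each Fourier mode by the transmission phase of the sites it has crossed.
Dollard's simpler modifier suffices if the tail of the sum of squares is $o(1/\log N)$, and can fail if it is $O(1/\log N)$.
The same proofs apply to Schr\"odinger operators on $\R$ and $\Z$, and settle the endpoint $p=2$ of the theorem of Christ and Kiselev on $L^p$ potentials.
The main tool is an estimate of Jost solutions along the classical trajectories.
\end{abstract}

\section{Introduction and main results}

A quantum walk (QW) is a unitary dynamics in discrete space and time which plays the role of a random walk in quantum theory \cite{ABNVW}.
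With a constant coin it spreads linearly in time, and its rescaled position has an explicit limit law \cite{GJS,Konno}.
This paper asks how slowly a position dependent coin may approach its limit without destroying this picture.

Let $\cH=l^2(\Z,\C^2)$, and write $u_\uparrow,u_\downarrow$ for the components of $u$.
For $C:\Z\to U(2)$ we set
\begin{align*}
U=S\hat C,\qquad (\hat Cu)(x)=C(x)u(x),\qquad (Su)(x)=\begin{pmatrix}u_\uparrow(x-1)\\ u_\downarrow(x+1)\end{pmatrix}.
\end{align*}
The walk with a constant coin $C_0$ is denoted by $U_0$.
We write $\cH_\ac$, $\cH_{\rm pp}$ for the absolutely continuous and pure point subspaces of $U$, and $P_\ac$, $P_{\rm pp}$ for the projections onto them.
The notation $a\lesssim b$ stands for an inequality up to a constant factor.

The long time behavior is well understood when $C(x)-C_0$ is summable with some room.
For decay $|x|^{-1-\epsilon}$, Suzuki \cite{Suzuki} constructed the wave operators and proved a weak limit theorem; see also \cite{RST}.
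For perturbations with one or two finite moments, Maeda, Sasaki, Segawa, Suzuki and Suzuki \cite{MSSSS} obtained the dispersive estimate by means of Jost solutions.
Beyond $l^1$ the ordinary wave operators may fail to exist \cite{Wada1}.
The results known to us in that range \cite{MSW,Wada2} concern coins whose long range part varies slowly.

For Schr\"odinger operators the corresponding question has a long history, and the natural borderline is $L^2$.
Deift and Killip \cite{DeiftKillip} proved that $L^2$ potentials preserve the absolutely continuous spectrum, while potentials lying in every $L^p$, $p>2$, can destroy it \cite{KLS}.
Christ and Kiselev \cite{CK} constructed Dollard's modified wave operators for $V\in L^p$, $p<2$, and the ordinary ones if $V$ is also conditionally integrable.
The case $p=2$ was left open; see the survey \cite{DenisovKiselev}.
It was solved for massless Dirac operators and for strings, where all waves have the same speed \cite{BD,Denisov04}.
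In the dispersive case the closest results we know are the weak asymptotics of \cite{Denisov10} and the theorem of Denisov and Mohamed \cite{DM}, which requires an oscillation condition and a weight $\log^2$.

We treat all square summable perturbations.

\begin{assumption}[$l^2$ perturbation]\label{ass}
The limiting coin is $C_0=\begin{pmatrix}\rho&\bar\alpha\\-\alpha&\rho\end{pmatrix}$ with $0<|\alpha|<1$ and $\rho=\sqrt{1-|\alpha|^2}$.
The diagonal entries of $C(x)$ never vanish, and $q(x):=\|C(x)-C_0\|$ belongs to $l^2(\Z)$.
\end{assumption}

\begin{remark}
Any limiting coin with nonzero entries is brought to this form by multiplying $U$ by a constant and conjugating by $e^{\im\kappa x}$.
A coin with zero diagonal cuts the walk in two \cite[Appendix B]{MSSSS}.
\end{remark}

We need some notation for the free walk.
On $\Sigma=\{\lambda\in(-\pi,\pi): |\cos\lambda|<\rho\}$ define the momentum $\xi(\lambda)$ and the velocity $v(\lambda)$ by
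\begin{align}\label{disp}
\rho\cos\xi=\cos\lambda,\qquad v=\frac1{\xi'}=\sqrt{1-\frac{|\alpha|^2}{\sin^2\lambda}}>0 .
\end{align}
The equation $U_0\psi=e^{-\im\lambda}\psi$ has plane wave solutions $\psi^0_\pm(x,\lambda)=e^{\pm\im\xi x}e_\pm(\lambda)$, which travel with velocity $\pm v$.
With the normalization of Section \ref{sec:ref},
\begin{align}\label{F0}
\cF_0^{-1}(g_+,g_-)=\frac1{\sqrt{2\pi}}\int_\Sigma\big(g_+\psi_+^0+g_-\psi_-^0\big)\,d\lambda
\end{align}
defines a unitary map $\cF_0:\cH\to L^2(\Sigma,\C^2)$.

For a finite set $\Lambda\subset\Z$, consider the walk whose coin is $C(x)$ on $\Lambda$ and $C_0$ elsewhere.
For $\lambda\in\Sigma$ it has a unique generalized eigenfunction which equals $\psi_\pm^0$ plus a multiple of $\psi^0_\mp$ near $\mp\infty$, and a multiple $\mathsf t_\Lambda^\pm(\lambda)\psi^0_\pm$ near $\pm\infty$.
The number $\mathsf t^\pm_\Lambda\ne0$ is the transmission coefficient of $\Lambda$.

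\begin{definition}\label{def:mod}
For $t>0$ let $n=\lfloor v(\lambda)t\rfloor$, $\Lambda_+=[0,n)$ and $\Lambda_-=[-n,0)$. Set
\begin{align*}
m_t^\pm(\lambda)=\frac{\mathsf t^\pm_{\Lambda_\pm}(\lambda)}{|\mathsf t^\pm_{\Lambda_\pm}(\lambda)|},\qquad
d_t^\pm(\lambda)=\prod_{x\in\Lambda_\pm}\frac{\mathsf t^\pm_{\{x\}}(\lambda)}{|\mathsf t^\pm_{\{x\}}(\lambda)|}.
\end{align*}
We denote by $M_t$ and $D_t$ the unitary operators which multiply $(\cF_0u)_\pm$ by $m_t^\pm$ and $d_t^\pm$.
\end{definition}

Thus $M_t$ is the exact phase shift of the part of the lattice crossed by time $t$.
The operator $D_t$ adds up the phase shifts of the single sites, and is the analog of Dollard's modifier \cite{Dollard}.
Our main result is the following.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the strong limit
\begin{align*}
W=\lim_{t\to\infty}U^{-t}U_0^tM_t
\end{align*}
exists. It is an isometry with range $\cH_\ac$, and $UW=WU_0$.
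In particular, $\|U^tu-U_0^tM_tW^*u\|\to0$ for every $u\in\cH_\ac$.
\end{theorem}

\begin{corollary}[Weak limit theorem]\label{cor:wlt}
Under Assumption \ref{ass}, let $u\in\cH_{\rm pp}\oplus\cH_\ac$ and $g=\cF_0W^*u$.
For every bounded continuous function $F$,
\begin{align*}
\lim_{t\to\infty}\sum_xF(x/t)\|(U^tu)(x)\|_{\C^2}^2=F(0)\|P_{\rm pp}u\|^2+\sum_\pm\int_\Sigma F(\pm v)|g_\pm|^2\,d\lambda .
\end{align*}
Moreover, $\|U^tP_\ac u\|_{l^\infty}\to0$.
\end{corollary}

The results for $p<2$ suggest that $D_t$ could replace $M_t$. This is false, and we locate the threshold.

\begin{theorem}\label{thm:dollard}
\begin{itemize}
\item[(i)] Suppose that Assumption \ref{ass} holds and $\sum_{|x|\ge N}q(x)^2=o(1/\log N)$.
Then $U^{-t}U_0^tD_t$ converges strongly to an isometry with range $\cH_\ac$.
\item[(ii)] For every $\kappa>0$ there is a real $V\in l^2(\Z)$ such that $\sum_xV(x)$ converges,
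\begin{align*}
\sum_{|x|\ge N}V(x)^2\le\frac\kappa{\log N}\qquad(N\ge2),
\end{align*}
and for the coin $C(x)=e^{\im V(x)}C_0$ neither $U^{-t}U_0^tD_t$ nor $U^{-t}U_0^t$ converges, even weakly.
\end{itemize}
\end{theorem}

We turn to Schr\"odinger operators $H=H_0+V$.
On $\R$ we take $H_0=-d^2/dx^2$, $\Sigma=(0,\infty)$ and $\lambda=\xi^2$, and a site $x\in\Z$ means the interval $[x,x+1)$.
On $\Z$ we take $H_0u(x)=-u(x+1)-u(x-1)$, $\Sigma=(-2,2)$ and $\lambda=-2\cos\xi$.
In both cases $v=1/\xi'>0$, $\psi_\pm^0=v^{-1/2}e^{\pm\im\xi x}$, and $q(x)$ is the $L^2$ norm of $V$ on the site $x$.
Definition \ref{def:mod} then makes sense as it stands.

\begin{theorem}\label{thm:schr}
Let $V$ be real and belong to $L^2(\R)$ or $l^2(\Z)$.
Then $e^{\im tH}e^{-\im tH_0}M_t$ converges strongly, as $t\to\infty$, to an isometry onto the absolutely continuous subspace of $H$ which intertwines $H_0$ and $H$.
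Both parts of Theorem \ref{thm:dollard} hold with $U^t$, $U_0^t$ replaced by $e^{-\im tH}$, $e^{-\im tH_0}$.
\end{theorem}

\begin{remark}
On $\R$ we have $d_t^+=\exp\big(-\frac{\im}{2\xi}\int_0^{2\xi t}V\big)$ up to a convergent factor, which is the modifier of \cite{CK}.
So the theorem of Christ and Kiselev is false at $p=2$ as stated, and becomes true when $D_t$ is replaced by $M_t$.
\end{remark}

\begin{remark}
We make no claim about the singular continuous subspace, which can be nontrivial for $L^2$ potentials \cite{KS}, and we obtain no rate of convergence.
\end{remark}

Let us describe the proof.
Let $\tau(x,\lambda)$ be the transmission coefficient of the half line $[x,\infty)$, with Dollard's phase removed.
A local trace formula in the spirit of \cite{DeiftKillip,Killip} shows that $\tau(x,\cdot)\to1$ in $L^2(d\lambda)$.
Convergence of this kind is enough when all waves have the same speed \cite{Denisov04}.
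With dispersion, one has to evaluate $\tau$ at the point $x=v(\lambda)t$, which depends on $\lambda$.
For an arbitrary dependence this leads to the nonlinear Carleson problem \cite{MTT2}.

Our observation is that a monotone dependence can be handled directly.
We cut the lattice into blocks on which the perturbation has $l^1$ norm at most one.
By monotonicity, each block contributes to $\int\log|\tau(v(\lambda)t,\lambda)|\,d\lambda$ through a single interval of $\lambda$.
The contribution of the block alone is controlled by the trace formula.
Its interaction with the later blocks is holomorphic in $\lambda$, so we can move the interval into the upper half plane and apply Hilbert's inequality.
It follows that $|\tau|$ is close to $1$ along the trajectory, and then that $\tau$ is almost constant on most windows of width $t^{-1/2}$.
The constant need not be $1$.
Theorem \ref{thm:dollard} (ii) exploits this with a chirp, an idea used by Muscalu, Tao and Thiele \cite{MTT1} to produce a logarithmic divergence in the multilinear expansion of Jost solutions; see also \cite{Denisov26}.

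Section \ref{sec:ref} introduces the transfer matrices, and Section \ref{sec:jost} the Jost solutions.
Section \ref{sec:traj} contains the main estimate.
In Section \ref{sec:scat} we construct the spectral representation of $U$ on $\cH_\ac$.
Sections \ref{sec:main}, \ref{sec:dollard} and \ref{sec:schr} prove the three theorems.

\section{Reformulation by transfer matrices}\label{sec:ref}

As in \cite{CGMV,MSSSS}, we group the components of $u:\Z\to\C^2$ along the edges of $\Z$, and set $\mathbf u(x)=(u_\uparrow(x),u_\downarrow(x-1))^\top$.
The equation
\begin{align}\label{ev}
Uu=e^{-\im z}u
\end{align}
says that $C(x)u(x)=e^{-\im z}(u_\uparrow(x+1),u_\downarrow(x-1))^\top$. Solving for $\mathbf u(x+1)$ gives
\begin{align*}
\mathbf u(x+1)=T_z(x)\mathbf u(x),\qquad
T_z=\frac1{C_{22}}\begin{pmatrix}e^{\im z}\det C&C_{12}\\-C_{21}&e^{-\im z}\end{pmatrix}.
\end{align*}
The determinant $\det T_z=C_{11}/C_{22}$ has modulus one and does not depend on $z$.

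Let $\sigma_3=\mathrm{diag}(1,-1)$ and $[u,u'](x)=\mathbf u(x)^*\sigma_3\mathbf u'(x)$.
We call $[u,u]$ the flux of $u$.
Since $C(x)$ is unitary, a solution of \eqref{ev} satisfies
\begin{align}\label{flux}
[u,u](x)-[u,u](x+1)=(1-e^{-2\Im z})\|u(x)\|_{\C^2}^2 .
\end{align}
Hence $T_\lambda\in U(1,1)$ for real $\lambda$, and by analytic continuation $T_{\bar z}^*\sigma_3T_z=\sigma_3$.
In particular $[u,u']$ is constant if $u$ and $u'$ are solutions for conjugate values of $z$.

\begin{lemma}\label{lem:weyl}
For $\Im z>0$, the solutions of \eqref{ev} which are square summable at $+\infty$ form a one dimensional space, and their flux is nonnegative.
\end{lemma}

\begin{proof}
Take solutions with $\|\mathbf u(0)\|=1$ and with nonnegative flux at $N$, and let $N\to\infty$ along a subsequence.
By \eqref{flux}, the limit has nonnegative flux everywhere, and is therefore square summable at $+\infty$.
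Two independent decaying solutions would contradict $|\det T_z|=1$.
\end{proof}

For $\lambda\in\Sigma$ the free transfer matrix $T^0_\lambda$ has the distinct eigenvalues $e^{\pm\im\xi}$.
Its eigenvectors are orthogonal with respect to $\sigma_3$, so their fluxes are nonzero and of opposite sign.
By Lemma \ref{lem:weyl} and $\xi'>0$, the positive sign belongs to $e^{\im\xi}$.
We can therefore choose a real analytic matrix $P(\lambda)$ with
\begin{align*}
P^{-1}T^0_\lambda P=e^{\im\xi\sigma_3},\qquad P^*\sigma_3P=\sigma_3 .
\end{align*}
We describe a solution by its coordinates $w=(w_1,w_2)^\top=P^{-1}\mathbf u$.
The plane waves $\psi^0_+$ and $\psi^0_-$ are normalized by $w(0)=(1,0)^\top$ and $w(0)=(0,1)^\top$.

From now on we fix compact intervals $I\Subset I'\Subset I''\subset\Sigma$ and a small $\eta>0$, and set
\begin{align*}
\Omega'=I'+\im(0,2\eta],\qquad\Omega''=I''+\im(0,3\eta].
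\end{align*}
We always write $z=\lambda+\im s$.
If $\eta$ is small, $\xi$ and $P^{\pm1}$ are holomorphic near $I''+\im[-3\eta,3\eta]$, and $|e^{2\im\xi(z)}|\le e^{-cs}$ on $\Omega''$ with some $c>0$.
Equation \eqref{ev} becomes
\begin{align}\label{w}
w(x+1)=e^{\im\xi\sigma_3}\big(1+B(x,z)\big)w(x),\qquad\|B\|+\|\partial_zB\|\lesssim q(x),
\end{align}
and $1+B\in U(1,1)$ for real $z$.

For real $\lambda$ define $Y(x)\in U(1,1)$ by $e^{-\im\xi x\sigma_3}w(x)=Y(x)w(0)$.
Since $Y^{-1}=\sigma_3Y^*\sigma_3$,
\begin{align}\label{tY}
\mathsf t^+_{[0,x)}=1/\overline{Y_{11}(x)},\qquad \mathsf t^+_{\{x\}}=1/\overline{(1+B_{11}(x))}.
\end{align}

Fix $x_*>0$ such that $q(x)$ is small for $x\ge x_*$, in particular at most $1/8$.
For such $x$ put
\begin{align*}
\varphi(x,z)=\frac1{2\im}\log\frac{1+B_{11}(x,z)}{1+\overline{B_{11}(x,\bar z)}},\qquad\Phi(x,z)=\sum_{x_*\le y<x}\varphi(y,z).
\end{align*}
On the real axis $\varphi$ is the argument of $\mathsf t^+_{\{x\}}$.
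Continuing the identity $|1+B_{11}|^2=1+|B_{21}|^2$ analytically, we obtain
\begin{align}\label{phi}
|\varphi|+|\partial_z\varphi|\lesssim q(x),\qquad e^{-\im\varphi}(1+B_{11})=1+O(q(x)^2).
\end{align}

By a \emph{truncation} we mean a coin obtained from $C$ by putting $C_0$ at some set of sites.
The constants in our estimates are the same for all truncations.
We work near $+\infty$ throughout.
The reflection $x\mapsto-1-x$, $\uparrow\leftrightarrow\downarrow$ preserves Assumption \ref{ass} and gives the statements near $-\infty$.

\section{Jost solutions}\label{sec:jost}

Let $z\in\Omega''$, and let $w$ be the coordinates of a nonzero solution from Lemma \ref{lem:weyl}.
Since $P(z)^*\sigma_3P(z)=\sigma_3+O(s)$ and the flux is nonnegative, the ratio $r(x,z)=w_2(x)/w_1(x)$ satisfies $|r|\le2$ if $\eta$ is small.
For $x\ge x_*$ we set
\begin{gather*}
\ell(x,z)=\log\big(e^{-\im\varphi}(1+B_{11}+B_{12}r)\big),\qquad
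\tau(x,z)=\exp\sum_{y\ge x}\ell(y,z),\\
\eps(x)^2=\sum_{y\ge x}q(y)^2 .
\end{gather*}

\begin{lemma}\label{lem:ric}
For $z\in\Omega''$ and $x_*\le x<x'\le\infty$,
\begin{gather}
|r(x)|\lesssim\sum_{x\le y<x'}q(y)e^{-cs(y-x)}+e^{-cs(x'-x)},\label{r}\\
\sum_{y\ge x}|\ell(y)|\lesssim\eps(x)^2/s.\label{ell}
\end{gather}
If $\tilde r$, $\tilde\ell$ belong to a truncation which agrees with $C$ on $[x,x')$, and $x'<\infty$, then
\begin{equation}\label{diff}
\begin{gathered}
|r(x)-\tilde r(x)|\le e^{-cs(x'-x)}|r(x')-\tilde r(x')|\prod_{x\le y<x'}\big(1+O(q(y))\big),\\
|\ell(x)-\tilde\ell(x)|\lesssim q(x)|r(x)-\tilde r(x)|.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{w},
\begin{align*}
r(x)=\frac{(1+B_{11})\zeta-B_{21}}{1+B_{22}-B_{12}\zeta},\qquad\zeta=e^{2\im\xi}r(x+1).
\end{align*}
On $|\zeta|\le2$ the right side equals $\zeta+O(q(x))$ and has derivative $1+O(q(x))$.
Iteration gives \eqref{r} and the first bound in \eqref{diff}. The second is clear from the definition of $\ell$.
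By \eqref{phi} we have $|\ell|\lesssim q^2+q|r|$.
Thus \eqref{ell} follows from \eqref{r} with $x'=\infty$ and Young's inequality.
\end{proof}

For the truncation to $x<N$ we have $r(N)=0$, so $r$ and $\tau$ are holomorphic and continuous up to the real axis.
By Lemma \ref{lem:ric} and dominated convergence they tend to the functions for $C$ as $N\to\infty$, locally uniformly for $s>0$.
The latter are therefore holomorphic too.

\begin{lemma}\label{lem:trace}
There is a constant $K_0$ such that, for all $x\ge x_*$,
\begin{align*}
h(x,z):=K_0\eps(x)^2-\log|\tau(x,z)|\ge0\qquad\text{on }\Omega'.
\end{align*}
The boundary values satisfy $|\tau|^2+|r|^2\le1$ a.e.\ on $I'$. Moreover,
\begin{gather}
\int_I\big|\log|\tau(x,\lambda+\im s)|\big|\,d\lambda\lesssim\eps(x)^2\qquad(0<s\le\eta),\label{trace}\\
\int_{I}|\tau(x,\lambda)-\tau(x,z)|^2\,d\omega_z(\lambda)\lesssim h(x,z),\label{schur}
\end{gather}
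where $\omega_z$ is the harmonic measure of $\Omega'$ at an interior point $z$.
\end{lemma}

\begin{proof}
Consider first the truncation to $x<N$.
For real $z$ the flux is constant and $|\tau(x)|=|w_1(N)/w_1(x)|$, so $|\tau|^2+|r|^2=1$ on $I''$.
At a point $\zeta$ on one of the other three sides of $\Omega''$, \eqref{ell} gives $\log|\tau|\lesssim\eps(x)^2/\Im\zeta$.
On these sides the harmonic measure of $\Omega''$ at $z\in\Omega'$ has density $O(\Im z\,\Im\zeta)$, as one sees by odd reflection across the real axis.
Since $\log|\tau|$ and $\log(|\tau|^2+|r|^2)$ are subharmonic, we obtain
\begin{align*}
\log|\tau|\lesssim\eps(x)^2s,\qquad\log(|\tau|^2+|r|^2)\lesssim s\qquad\text{on }\Omega'.
\end{align*}
These bounds pass to the limit $N\to\infty$ and give the first two claims.

Fix $z_0\in I+\frac32\im\eta$. By \eqref{ell}, $h(x,z_0)\lesssim\eps(x)^2$.
The harmonic measure of $I'+\im(s,2\eta)$ at $z_0$ has density bounded below on $I+\im s$, uniformly in $0<s\le\eta$.
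As $h\ge0$, this proves \eqref{trace}.
Finally, $\tau$ is holomorphic and bounded by $e^{K_0\eps(x)^2}$ on $\Omega'$. Hence
\begin{align*}
\int_{\partial\Omega'}|\tau-\tau(z)|^2d\omega_z=\int_{\partial\Omega'}|\tau|^2d\omega_z-|\tau(z)|^2\le e^{2K_0\eps(x)^2}\big(1-e^{-2h(x,z)}\big),
\end{align*}
which implies \eqref{schur}.
\end{proof}

We define the Jost solution $\psi(\cdot,z)$ by its coordinates
\begin{align}\label{jost}
w(x)=\frac{e^{\im(\xi x+\Phi(x,z))}}{\tau(x,z)}\begin{pmatrix}1\\r(x,z)\end{pmatrix},\qquad x\ge x_* .
\end{align}
By the definition of $\ell$ this solves \eqref{w}, and we extend it to all $x$ by the equation.

\begin{proposition}\label{prop:jost}
For a.e.\ $\lambda\in I$ the limit $\psi(\cdot,\lambda)=\psi(\cdot,\lambda+\im0)$ exists and has flux $1$.
\end{proposition}

\begin{proof}
The functions $r$ and $\tau$ are bounded on $\Omega'$, and $\tau\not\equiv0$.
So they have boundary values a.e., and that of $\tau$ is nonzero.
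By \eqref{ell} and \eqref{schur} at $z_0$, we have $\tau(x,\cdot)\to1$ in $L^2(I)$ as $x\to\infty$.
Along a subsequence $\tau\to1$ a.e., and then $r\to0$ a.e.
The flux $(1-|r|^2)/|\tau|^2$ does not depend on $x$, so it equals $1$.
\end{proof}

Let $\psi^\sharp(\cdot,\lambda)$ have the coordinates
\begin{align}\label{sharp}
w^\sharp(x)=\det Y(x)\,\big(\overline{w_2(x)},\overline{w_1(x)}\big)^\top .
\end{align}
It is a solution because the transfer matrices lie in $U(1,1)$, and $[\psi,\psi^\sharp]=0$, $[\psi^\sharp,\psi^\sharp]=-1$.
Note that $\det Y(x)$ does not depend on $\lambda$.

We also set $\vartheta(\lambda)=-\arg w_1(0)$ and $\psi_+=e^{\im\vartheta}\psi$.
The solution $\psi_+$ is a boundary value of decaying solutions, has flux $1$, and its first coordinate at $0$ is positive.
These properties determine it, so it is independent of $I$ and defined a.e.\ on $\Sigma$.
By reflection we obtain a solution $\psi_-$ attached to $-\infty$, with flux $-1$.

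\section{Jost solutions along classical trajectories}\label{sec:traj}

We will use Hilbert's inequality in the form
\begin{align}\label{hilbert}
\int_0^{2\eta}\Big(\sum_{n\ge0}a_ne^{-csn}\Big)^2ds\lesssim\sum_{m,n\ge0}\frac{a_ma_n}{1+m+n}\lesssim\sum_{n\ge0}a_n^2\qquad(a_n\ge0).
\end{align}
The first lemma estimates one block. It is essential that the interval $J$ is arbitrary.

\begin{lemma}\label{lem:block}
Let $\Lambda=[y_0,y_1)$ with $y_0\ge x_*$ and $\sum_\Lambda q\le1$.
Let $R$ be a nonincreasing function such that $|r(y_1,\lambda+\im s)|\le R(s)$ for $\lambda\in I$ and $0<s\le 2\eta$.
Then for every interval $J\subset I$ and $0<s_0\le\eta$,
\begin{align*}
\Big|\int_J\Re\sum_{y\in\Lambda}\ell(y,\lambda+\im s_0)\,d\lambda\Big|\lesssim\sum_{y\in\Lambda}q(y)^2+\int_{s_0}^{2\eta}R(s)^2\,ds .
\end{align*}
\end{lemma}

\begin{proof}
Let $\tilde r,\tilde\ell,\tilde\tau$ belong to the truncation which keeps $C$ only on $\Lambda$.
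Then $\tilde r(y_1)=0$ and $\Re\sum_\Lambda\tilde\ell=\log|\tilde\tau(y_0,\cdot)|$.
By \eqref{trace}, the integral of this function over $J+\im s_0$ is $O(\sum_\Lambda q^2)$.

The difference $Z=\sum_\Lambda(\ell-\tilde\ell)$ is holomorphic. By \eqref{diff} and $\sum_\Lambda q\le1$,
\begin{align*}
|Z(\lambda+\im s)|\lesssim Q(s)R(s),\qquad Q(s)=\sum_{y\in\Lambda}q(y)e^{-cs(y_1-y)}.
\end{align*}
By Cauchy's theorem we may integrate $Z$ over the other three sides of the rectangle $J+\im[s_0,2\eta]$.
Since $QR$ is nonincreasing and $s_0\le\eta$, each side contributes $O(\int_{s_0}^{2\eta}QR\,ds)$.
It remains to use $2QR\le Q^2+R^2$ and to apply \eqref{hilbert} to $Q$.
\end{proof}

In the rest of this section we assume that $v'\ne0$ on $I$. By \eqref{disp} this only excludes $\lambda=\pm\pi/2$.
For large $t$ we set
\begin{gather*}
\delta=t^{-1/2},\qquad\lambda_l=l\delta,\qquad\Delta_l=[\lambda_l-\delta,\lambda_l+\delta],\\
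x_l=\lfloor v(\lambda_l)t\rfloor,\qquad\eps_t=\eps\big(\tfrac t2\min\nolimits_Iv\big).
\end{gather*}
The index $l$ runs over the $O(1/\delta)$ integers with $\Delta_l\subset I$.
The sequence $x_l$ is monotone, and its spacing is comparable to $t\delta=1/\delta$.

\begin{proposition}\label{prop:key}
For $\delta\le s_0\le\eta$ we have
\begin{align*}
\delta\sum_lh(x_l,\lambda_l+\im s_0)\lesssim\eps_t^2 .
\end{align*}
\end{proposition}

\begin{proof}
By Harnack's inequality, $\delta h(x_l,\lambda_l+\im s_0)\lesssim\int_{\lambda_l}^{\lambda_{l+1}}h(x_l,\lambda+\im s_0)\,d\lambda$.
It therefore suffices to prove
\begin{align}\label{stair}
\Big|\sum_l\int_{\lambda_l}^{\lambda_{l+1}}\Re\sum_{y\ge x_l}\ell(y,\lambda+\im s_0)\,d\lambda\Big|\lesssim\eps_t^2 .
\end{align}
The terms with $y\ge\max_lx_l$ contribute $O(\eps_t^2)$ by \eqref{trace}.

We partition $[\min_l x_l,\max_l x_l)$ into blocks.
An interval between two consecutive points $x_l$ is kept as one block if the sum of $q$ over it is at most $1$.
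Otherwise we cut it into blocks with $1/4\le\sum_\Lambda q\le1$, which is possible since $q\le1/8$.
A block $\Lambda=[y_0,y_1)$ occurs in \eqref{stair} for those $l$ with $x_l\le y_0$.
By monotonicity the corresponding intervals $[\lambda_l,\lambda_{l+1}]$ form a single interval $J$, so Lemma \ref{lem:block} applies.
The terms $\sum_\Lambda q^2$ add up to at most $\eps_t^2$, and we only have to choose $R$.

Suppose that $y_1$ is not one of the $x_l$.
Then the next block $\Lambda'=[y_1,y_2)$ satisfies $\sum_{\Lambda'}q\ge1/4$.
In \eqref{r} with $x=y_1$ and $x'=y_2$, the last term is thus at most four times the sum.
So we can take for $R$ a constant multiple of $\sum_{y\in\Lambda'}q(y)e^{-cs(y-y_1)}$, and \eqref{hilbert} gives $\int R^2\lesssim\sum_{\Lambda'}q^2$.
These terms add up to $O(\eps_t^2)$.

Suppose that $y_1=x_l$. We use \eqref{r} with $x'=\infty$.
After the substitution $s\mapsto s_0+s$, \eqref{hilbert} gives
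\begin{align*}
\int_{s_0}^{2\eta}R^2\,ds\lesssim\sum_{y\ge x_l}q(y)^2e^{-2cs_0(y-x_l)}.
\end{align*}
The spacing of the $x_l$ is comparable to $1/\delta\ge1/s_0$, so the sum over $l$ is again $O(\eps_t^2)$.
\end{proof}

We deduce that the Jost solutions are plane waves on most boxes of size $t^{1/2}\times t^{-1/2}$ along the curve $x=v(\lambda)t$.
Set
\begin{align*}
\gamma_l=\Im\sum_{y\ge x_l}\ell(y,\lambda_l+\im\delta),\qquad
\theta_l=\Phi(x_l,\lambda_l)-\gamma_l,\qquad\theta_l^\sharp=\arg\det Y(x_l)-\theta_l .
\end{align*}
For a large constant $K$ let $X_l=\{x: |x-x_l|\le K/\delta\}$.
This set contains $\lfloor v(\lambda)t\rfloor$ for all $\lambda\in\Delta_l$.

\begin{proposition}\label{prop:box}
For fixed $K$ there are measurable sets $G_l\subset\Delta_l$, depending on $t$, such that $\sum_l|\Delta_l\setminus G_l|\to0$ as $t\to\infty$ and, uniformly in $l$, $\lambda\in G_l$ and $x\in X_l$,
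\begin{gather}
\psi(x,\lambda)=e^{\im\theta_l}\psi_+^0(x,\lambda)+o(1),\qquad\psi^\sharp(x,\lambda)=e^{\im\theta^\sharp_l}\psi_-^0(x,\lambda)+o(1),\label{box1}\\
m_t^+(\lambda)=e^{\im(\vartheta(\lambda)+\theta_l)}+o(1),\qquad\Phi(x,\lambda)=\theta_l+\gamma_l+o(1).\label{box2}
\end{gather}
\end{proposition}

\begin{proof}
For $\lambda\in\Delta_l$ let
\begin{align*}
b_l(\lambda)=|\tau(x_l,\lambda)-e^{\im\gamma_l}|^2+\sum_{|y-x_l|\le2K/\delta}q(y).
\end{align*}
The harmonic measure at $z_l=\lambda_l+\im\delta$ has density $\gtrsim1/\delta$ on $\Delta_l$.
By the definition of $h$, we also have $|\tau(x_l,z_l)-e^{\im\gamma_l}|^2\lesssim\eps_t^2+h(x_l,z_l)$.
We apply \eqref{schur} and Proposition \ref{prop:key} to the first term of $b_l$.
For the second term, note that $O(t)$ sites $y$ occur, each for $O(K)$ values of $l$, and use the Cauchy--Schwarz inequality.
The result is
\begin{align*}
\sum_l\int_{\Delta_l}b_l\,d\lambda\lesssim\eps_t^2+K\delta\sqrt t\,\eps_t\lesssim K\eps_t .
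\end{align*}
Let $G_l=\{b_l\le\eps_t^{1/2}\}$, with the null sets of Section \ref{sec:jost} removed.
Then $\sum_l|\Delta_l\setminus G_l|\lesssim K\eps_t^{1/2}\to0$.

Let $\lambda\in G_l$. Then $\tau(x_l,\lambda)=e^{\im\gamma_l}+o(1)$, and $r(x_l,\lambda)=o(1)$ because $|\tau|^2+|r|^2\le1$.
Since $q\in l^2$, we have $\sum_{0\le y\le N}q(y)=o(\sqrt N)$.
Hence, by \eqref{phi},
\begin{align*}
|\Phi(x,\lambda)-\Phi(x_l,\lambda_l)|\lesssim b_l(\lambda)+\delta\sum_{0\le y\le x_l}q(y)=o(1),
\end{align*}
which is the second part of \eqref{box2}.
Now \eqref{jost} and \eqref{sharp} give
\begin{align}\label{box3}
e^{-\im\xi x\sigma_3}w(x)=\begin{pmatrix}e^{\im\theta_l}\\0\end{pmatrix}+o(1),\qquad
e^{-\im\xi x\sigma_3}w^\sharp(x)=\begin{pmatrix}0\\e^{\im\theta^\sharp_l}\end{pmatrix}+o(1)
\end{align}
at $x=x_l$.
By \eqref{w} and the smallness of the second term of $b_l$, the same holds for $|x-x_l|\le2K/\delta$.
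This proves \eqref{box1}.

Finally take $x=\lfloor v(\lambda)t\rfloor$ and apply $Y(x)^{-1}=\sigma_3Y(x)^*\sigma_3$ to \eqref{box3}.
As $|Y_{21}|\le|Y_{11}|$, we get $w_1(0)=\overline{Y_{11}(x)}(e^{\im\theta_l}+o(1))$.
Comparing arguments and using \eqref{tY}, we obtain the first part of \eqref{box2}.
\end{proof}

\section{Stationary scattering theory}\label{sec:scat}

Write $U=\int e^{-\im\lambda}E(d\lambda)$, and $E(\chi)=\int\chi\,dE$ for bounded Borel functions $\chi$.
Since $U-U_0$ is compact, the absolutely continuous part of $E$ is carried by $\Sigma$.
For $f\in\cH_\ac$, the Radon--Nikodym theorem gives integrable functions $\lambda\mapsto f_\lambda(x)$ such that
\begin{align}\label{exp}
(E(\chi)f)(x)=\frac1{\sqrt{2\pi}}\int_\Sigma\chi(\lambda)f_\lambda(x)\,d\lambda .
\end{align}
As $U$ has finite range, $f_\lambda$ solves \eqref{ev} with $z=\lambda$ for a.e.\ $\lambda$.
We define
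\begin{align*}
(\cF f)_\pm(\lambda)=\pm[\psi_\pm(\cdot,\lambda),f_\lambda].
\end{align*}
Clearly $\cF E(\chi)=\chi\cF$.
For $U_0$ we have $\psi_\pm=\psi^0_\pm$ and $[\psi^0_+,\psi^0_-]=0$, so \eqref{exp} becomes \eqref{F0}.

\begin{proposition}\label{prop:F}
The map $\cF:\cH_\ac\to L^2(\Sigma,\C^2)$ is unitary.
\end{proposition}

\begin{proof}
Let $G(z)=(1-e^{\im z}U)^{-1}$. Then $G(\bar z)=1-G(z)^*$, and
\begin{align*}
G(\lambda+\im s)-G(\lambda-\im s)=\sum_{n\in\Z}e^{\im n\lambda-s|n|}U^n
\end{align*}
is $2\pi$ times the Poisson integral of $E$.
Let $f$ have finite support.
For a.e.\ $\lambda$ the limits $u=G(\lambda+\im0)f$ and $u'=G(\lambda-\im0)f$ exist at every site, and
\begin{align*}
(P_\ac f)_\lambda=\frac{u-u'}{\sqrt{2\pi}},\qquad
\frac{\|E(d\lambda)P_\ac f\|^2}{d\lambda}=\frac{2\Re\langle f,u\rangle-\|f\|^2}{2\pi}.
\end{align*}
Away from the support of $f$, both $G(z)f$ and $G(\bar z)f$ are decaying solutions.
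The form $[\cdot,\cdot]$ of two decaying solutions with conjugate parameters is constant, hence zero.
Passing to the limit, we find that $u=c_\pm\psi_\pm$ and $[\psi_\pm,u']=0$ near $\pm\infty$.
Thus $\cF P_\ac f=(2\pi)^{-1/2}(c_+,c_-)$.
On the other hand $u-f=e^{\im\lambda}Uu$, so for large $N$
\begin{align*}
2\Re\langle f,u\rangle-\|f\|^2&=\sum_{|x|\le N}\big(\|u(x)\|^2-\|(Uu)(x)\|^2\big)\\
&=[u,u](N+1)-[u,u](-N)=|c_+|^2+|c_-|^2 .
\end{align*}
By polarization, $\cF$ is isometric on the span of the vectors $E(\chi)P_\ac f$, which is dense in $\cH_\ac$.
By \eqref{exp}, convergence in $\cH_\ac$ implies convergence of $f_\lambda(x)$ in $L^1(d\lambda)$.
So $\cF$ is isometric on all of $\cH_\ac$.

The range of $\cF$ is closed and invariant under multiplication by bounded functions.
For surjectivity it is therefore enough to show that, for a.e.\ $\lambda$, the map $f\mapsto(c_+,c_-)$ is onto $\C^2$ when $f$ ranges over the vectors supported in $[-2,2]$.
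Take $f=(1-e^{\im\lambda}U)(1_{\pm x>0}\psi_\pm)$.
Then $u-1_{\pm x>0}\psi_\pm$ solves \eqref{ev} and is a multiple of both $\psi_+$ and $\psi_-$.
These have fluxes of opposite sign, so it vanishes.
We obtain $(c_+,c_-)=(1,0)$ and $(0,1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that the limit is $W=\cF^{-1}\cF_0$. The other claims then follow from Proposition \ref{prop:F}.
Let $v'\ne0$ on $I$, and let $g$ be smooth and supported in the interior of $I$. Set
\begin{align*}
f=\cF^{-1}(e^{-\im\vartheta}g,0),\qquad f^0=\cF_0^{-1}(e^{-\im\vartheta}g,0).
\end{align*}
As $I$ and $g$ vary, the vectors $f^0$ and their left moving counterparts span a dense subspace of $\cH$.
So it suffices to prove $\|U^tf-U_0^tM_tf^0\|\to0$.

We have $[\psi,f_\lambda]=g$, and hence $f_\lambda=g\psi+g^\sharp\psi^\sharp$ on $I$ with some function $g^\sharp$.
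Since $[\psi_-,f_\lambda]=0$ and $\psi_-$ has negative flux, $f_\lambda$ has nonnegative flux. That is, $|g^\sharp|\le|g|$.

Choose $0\le\chi\in C_c^\infty((-1,1))$ with $\sum_{l\in\Z}\chi(\cdot-l)=1$, and put $\chi_l(\lambda)=\chi(\lambda/\delta-l)$.
We consider the wave packets
\begin{align*}
p_l&=\frac1{\sqrt{2\pi}}\int e^{-\im t\lambda}\chi_l\,(g\psi+g^\sharp\psi^\sharp)\,d\lambda,&
p_l^0&=\frac{e^{\im\theta_l}}{\sqrt{2\pi}}\int e^{-\im t\lambda}\chi_l\,g\,\psi_+^0\,d\lambda .
\end{align*}
For large $t$, \eqref{exp} and \eqref{box2} give
\begin{align}\label{sum}
U^tf=\sum_lp_l,\qquad\Big\|U_0^tM_tf^0-\sum_lp_l^0\Big\|\to0,\qquad\|p_l\|=\|p_l^0\|=\|\chi_lg\|_{L^2}.
\end{align}
We also have
\begin{align}\label{packet}
|p_l^0(x)|\lesssim\delta\,(1+\delta|x-x_l|)^{-3}.
\end{align}
Indeed, the phase $\xi(\lambda)x-t\lambda$ has derivative $\xi'(x-vt)$.
Suppose that $\delta|x-x_l|$ is large, and use the variable $\lambda/\delta$.
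Then the first derivative of the phase is comparable to $\delta|x-x_l|$, and the higher ones are $O(\delta^2|x|)=O(\delta|x-x_l|)$.
Three integrations by parts give \eqref{packet}.

It remains to show that $\|\sum_le_l\|\to0$, where $e_l=p_l-p_l^0$.

\emph{Step 1. For fixed $K$, $\sum_l\|e_l\|_{l^2(X_l)}^2\to0$.}
Since $\cF$ and $\cF_0$ are unitary, restricting the integrals to $G_l$ changes $p_l$ and $p_l^0$ by $O(|\Delta_l\setminus G_l|^{1/2})$ in norm.
The sum of the squares of these errors tends to zero.
On $G_l$ we insert \eqref{box1}.
This produces an error $o(\delta)$ at each of the $O(K/\delta^2)$ pairs $(l,x)$ with $x\in X_l$, which is negligible as well.
The term with $g$ now cancels against $p_l^0$.

After restoring $\Delta_l\setminus G_l$ in the remaining term, we are left with
\begin{align*}
\sum_l\Big\|\int e^{-\im t\lambda}\chi_l\,g^\sharp\,\psi_-^0\,d\lambda\Big\|^2_{l^2(X_l)} .
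\end{align*}
This is $O(\|g^\sharp\|_{L^2}^2)$ uniformly in $t$, so by approximation we may assume that $g^\sharp$ is smooth.
For $x\in X_l$ we have $x>0$, and the derivative of the phase $-\xi x-t\lambda$ is at least $t$ in modulus.
One integration by parts bounds each integral by $O(1/t)=O(\delta^2)$.
The sum is then $O(K\delta^2)$.

\emph{Step 2. $\sum_l\|e_l\|^2\to0$.}
Since $\|p_l\|=\|p_l^0\|$,
\begin{align*}
\|e_l\|^2=-2\Re\langle e_l,p_l^0\rangle\le2\|e_l\|_{l^2(X_l)}\|p_l^0\|+4\|p_l^0\|\,\|p_l^0\|_{l^2(\Z\setminus X_l)} .
\end{align*}
We have $\sum_l\|p_l^0\|^2\le\|g\|_{L^2}^2$, and $\sum_l\|p_l^0\|^2_{l^2(\Z\setminus X_l)}\lesssim K^{-5}$ by \eqref{packet}.
We sum over $l$, let $t\to\infty$, and then let $K\to\infty$.

\emph{Step 3. The errors are almost orthogonal.}
By the spectral theorem, $(U-e^{-\im\lambda_l})p_l$ and $(U_0-e^{-\im\lambda_l})p_l^0$ have norm at most $\delta\|\chi_lg\|_{L^2}$.
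By \eqref{packet} and the spacing of the $x_l$,
\begin{align*}
\sum_l\|(U-U_0)p_l^0\|^2\le\sum_xq(x)^2\sum_l|p_l^0(x)|^2\lesssim\delta^2 .
\end{align*}
Therefore $\sum_l\|(U-e^{-\im\lambda_l})e_l\|^2\lesssim\delta^2$.
For $L\ge1$ let $A_l=1+(L\delta)^{-2}|U-e^{-\im\lambda_l}|^2$.
The points $\lambda_l$ are $\delta$-separated, so $\|\sum_lA_l^{-1}\|\lesssim L$.
By the Cauchy--Schwarz inequality,
\begin{align*}
\Big\|\sum_le_l\Big\|^2\le\Big\|\sum_lA_l^{-1}\Big\|\sum_l\langle e_l,A_le_l\rangle\lesssim L\sum_l\|e_l\|^2+\frac1L .
\end{align*}
We conclude by letting $t\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wlt}]
We may assume $F\in C_c^\infty(\R)$, because the limit measure has total mass $\|u\|^2$.
Let $f$ be as above. We have shown that $U^tf=\sum_lp_l^0+o(1)$ in $\cH$.
By \eqref{packet} the sum is $O(\delta)$ in $l^\infty$.
By density, this proves the last claim of the corollary.

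Let $\tilde f$ and $\tilde p_l^0$ be defined with $F(v)g$ in place of $g$.
By \eqref{packet} and its proof, both $F(x/t)p_l^0(x)$ and $\tilde p^0_l(x)$ differ from $F(v(\lambda_l))p_l^0(x)$ by $O(\delta^2(1+\delta|x-x_l|)^{-2})$.
The sum of these errors over $l$ is $O(\delta)$ in $l^2$.
Hence $F(x/t)U^tf-U^t\tilde f\to0$. By density and reflection,
\begin{align*}
U^{-t}F(x/t)U^tP_\ac\to\cF^{-1}\,\mathrm{diag}\big(F(v),F(-v)\big)\,\cF P_\ac
\end{align*}
strongly.
On each eigenvector of $U$, the operator $U^{-t}F(x/t)U^t$ tends to $F(0)$. The corollary follows.
\end{proof}

\section{Proof of Theorem \ref{thm:dollard}}\label{sec:dollard}

\begin{proof}[Proof of Theorem \ref{thm:dollard} (i)]
The function $h(x_l,\cdot)$ is nonnegative and harmonic on $\Omega'$.
So $|\partial_z\log\tau|=|\nabla h|\lesssim h/s$ on $I+\im(0,\eta]$.
We integrate from $\lambda_l+\im\eta$ down to $\lambda_l+\im\delta$, and use \eqref{ell} at the upper end.
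By Proposition \ref{prop:key},
\begin{align*}
\delta\sum_l|\gamma_l|\lesssim\eps_t^2+\int_\delta^\eta\delta\sum_lh(x_l,\lambda_l+\im s)\,\frac{ds}s\lesssim\eps_t^2\log t\to0 .
\end{align*}
By \eqref{tY}, $d_t^+$ equals $e^{\im\Phi(\lfloor vt\rfloor,\lambda)}$ times a unimodular function which does not depend on $t$.
Thus \eqref{box2} shows that $\overline{m_t^+}d_t^+$ converges in measure on $I$.
The same holds for left moving waves, so $M_t^*D_t$ converges strongly to a unitary multiplier.
The claim follows from Theorem \ref{thm:main}.
\end{proof}

For (ii), let $C(x)=e^{\im V(x)}C_0$. Then $T_\lambda(x)=T^0_{\lambda+V(x)}$, so that
\begin{align}\label{Ystep}
Y(x+1)=\left(1+V(x)\begin{pmatrix}\im\mu_1&\beta e^{-2\im\xi x}\\\bar\beta e^{2\im\xi x}&\im\mu_2\end{pmatrix}+O(V(x)^2)\right)Y(x)
\end{align}
with real analytic functions $\mu_1,\mu_2,\beta$ of $\lambda$, of which $\mu_1,\mu_2$ are real valued.
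If $\beta$ vanished on an interval, the eigenlines of $T^0_\lambda$ would be constant there.
This is not the case, since $T^0_\lambda$ and $T^0_{\lambda'}$ do not commute when $\sin\lambda\ne\sin\lambda'$.
We fix an interval $I$ on which
\begin{align*}
\beta\ne0,\qquad v'\ne0,\qquad4\xi\notin2\pi\Z,
\end{align*}
and a smooth function $F$ such that $F'(v(\lambda))=2\xi(\lambda)$ on $I$. Note that $F''\ne0$ on $v(I)$.

Let $0<\kappa\le1$. For large $T$ set $\eps=(\kappa/\log T)^{1/2}$ and $A=\eps T^{-1/2}$.
Let $[y_0,y_1)$ be the set of integers in $Tv(I)$, and put
\begin{align}\label{chirp}
V(x)=A\cos\big(TF(x/T)\big),\qquad y_0\le x<y_1 .
\end{align}
The wave with parameter $\lambda$ is in resonance with this potential at the site $y_*=\lfloor v(\lambda)T\rfloor$.
So all waves with $\lambda\in I$ reach their resonances at the same time $T$.

\begin{lemma}\label{lem:chirp}
Fix $\lambda$ in the interior of $I$, and let $\Gamma(\lambda)=-\kappa|\beta|^2/\big(8F''(v(\lambda))\big)$. As $T\to\infty$,
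\begin{align*}
Y(y_*)Y(y_0)^{-1}=e^{\im\Gamma\sigma_3}+O(\eps),\qquad Y(y_1)Y(y_*)^{-1}=e^{-\im\Gamma\sigma_3}+O(\eps).
\end{align*}
\end{lemma}

\begin{proof}
Since $F'$ stays away from $2\pi\Z$, summation by parts shows that the partial sums of $V$ are $O(A)$.
The substitution of $\exp\big(\im\,\mathrm{diag}(\mu_1,\mu_2)\sum_{y_0\le y<x}V(y)\big)Y(x)$ for $Y(x)$ changes it by a factor $1+O(A)$ and removes the diagonal term of \eqref{Ystep}.
The matrix of one step becomes $1+\mathbf N(x)+O(A^2)$, where
\begin{align*}
\mathbf N=\begin{pmatrix}0&n\\\bar n&0\end{pmatrix},\qquad n=n_++n_-,\qquad n_\pm(x)=\frac{\beta A}2e^{\im(\pm TF(x/T)-2\xi x)} .
\end{align*}
Let $Q(x)=\sum_{y_0\le y<x}n(y)$ for $y_0\le x\le y_*$, and let $\mathbf Q$ be the matrix formed from $Q$ in the same way.

Write $d=|x-y_*|$.
The phase increment of $n_-$ stays away from $2\pi\Z$.
That of $n_+$ is
\begin{align*}
\omega(x)=F''(v(\lambda))\frac{x-y_*}T+O\Big(\frac{d^2}{T^2}+\frac1T\Big),
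\end{align*}
and for $d\ge\sqrt T$ its distance from $2\pi\Z$ is comparable to $d/T$.
Summing by parts twice, we get
\begin{align}\label{Q}
Q(x)=\frac{n_+(x)}{e^{\im\omega(x)}-1}+O\Big(A+\frac{AT^2}{d^3}\Big)\qquad(d\ge\sqrt T).
\end{align}
Estimating the terms with $d<\sqrt T$ trivially, we see that $|Q|\lesssim AT/(d+\sqrt T)\le\eps$ for all $x$. Consequently
\begin{align}\label{Qsum}
\sum_xA|Q|\lesssim\eps^2\log T\le1,\qquad\sum_x\big(A|Q|^2+A^2\big)\lesssim\eps^2 .
\end{align}
Since $\mathbf Q(x+1)=\mathbf Q(x)+\mathbf N(x)$,
\begin{align*}
\big(1+\mathbf Q(x+1)\big)^{-1}\big(1+\mathbf N+O(A^2)\big)\big(1+\mathbf Q(x)\big)=1+\mathbf N\mathbf Q+O(A|Q|^2+A^2),
\end{align*}
and $\mathbf N\mathbf Q=\mathrm{diag}(n\bar Q,\bar nQ)$.
By \eqref{Qsum},
\begin{align*}
Y(y_*)Y(y_0)^{-1}=\mathrm{diag}(e^{Z},e^{\bar Z})+O(\eps),\qquad Z=\sum_{y_0\le x<y_*}n\bar Q .
\end{align*}

We insert \eqref{Q} into $Z$.
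Its error term and the sites with $d<\sqrt T$ contribute $O(\eps^2)$.
The product $n_-\bar n_+$ has frequency $-2F'$, which stays away from $2\pi\Z$.
By summation by parts it contributes $O(A^2\sqrt T)$.
Using $(e^{-\im\omega}-1)^{-1}=\im/\omega+O(1)$, we are left with
\begin{align*}
Z=\frac{\im|\beta|^2A^2T}{4F''(v(\lambda))}\sum_{y_0\le x\le y_*-\sqrt T}\frac1{x-y_*}+O(\eps^2)=\im\Gamma+O(\eps^2).
\end{align*}
On $[y_*,y_1]$ we use $Q(x)=-\sum_{x\le y<y_1}n(y)$, which satisfies \eqref{Q} too.
The only change is the sign of $x-y_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dollard} (ii)]
Let $T_j=2^{4^j}$ for $j\ge j_0$, with $j_0$ large.
Define $V$ by \eqref{chirp} on the disjoint sets $T_jv(I)$, and let $V=0$ elsewhere.
The corresponding numbers $\eps_j\lesssim2^{-j}$ are summable.
The series $\sum_xV(x)$ converges, and $\sum_{x\ge N}V(x)^2\lesssim\kappa/\log N$ with a constant independent of $\kappa$.
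It thus suffices to treat all small $\kappa$, for which $0<|\Gamma|<2\pi$ on $I$.

Fix $\lambda$ in the interior of $I$.
By Lemma \ref{lem:chirp}, the whole $j$th block multiplies $Y$ by $1+O(\eps_j)$.
So $Y$ has a limit $Y_\infty\in U(1,1)$ along the gaps between the blocks, while $Y(\lfloor v(\lambda)T_j\rfloor)\to e^{\im\Gamma\sigma_3}Y_\infty$.
Let $m_\infty(\lambda)$ be the phase of the $(1,1)$ entry of $Y_\infty$. By \eqref{tY},
\begin{align*}
m^+_t\to m_\infty\ \text{ along }t=T_j^2,\qquad m_t^+\to e^{\im\Gamma}m_\infty\ \text{ along }t=T_j .
\end{align*}
On the other hand $d_t^+$ converges, since $\varphi=\mu_1V+O(V^2)$.
Hence $M_t^*D_t$ has no weak limit.
If $U^{-t}U_0^tD_t$ had one, then Theorem \ref{thm:main} would imply that
\begin{align*}
\langle u,M_t^*D_tu'\rangle=\langle U^{-t}U_0^tM_tu,\,U^{-t}U_0^tD_tu'\rangle
\end{align*}
converges for all $u,u'$, a contradiction.
The same argument applies with $1$ in place of $D_t$.
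\end{proof}

\section{Proof of Theorem \ref{thm:schr}}\label{sec:schr}

\begin{proof}
We check, section by section, the properties of the walk which were used.

\emph{Transfer matrices.}
Replace \eqref{ev} by $Hu=zu$.
On $\Z$ let $\mathbf u(x)=(u(x),u(x-1))^\top$, with flux $2\Im\big(\overline{u(x-1)}u(x)\big)$.
On $\R$ let $\mathbf u(x)=(u(x),u'(x))^\top$, with flux $2\Im\big(\overline{u(x)}u'(x)\big)$.
In both cases $[\cdot,\cdot]$ is a Hermitian form of signature $(1,1)$, and
\begin{align}\label{fluxH}
[u,u](x)-[u,u](x+1)=2\Im\langle u,Hu\rangle_x ,
\end{align}
where the inner product is taken over the site $x$ and is antilinear in its first argument.
This replaces \eqref{flux}.
The transfer matrix from $x$ to $x+1$ is entire in $z$, has determinant $1$, and equals $T_z^0+O(q(x))$ locally uniformly in $z$.
The waves $\psi_\pm^0$ have flux $\pm1$ and are orthogonal for $[\cdot,\cdot]$. We take their data at $0$ as the columns of $P$.
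Thus Lemma \ref{lem:weyl} and \eqref{w}--\eqref{phi} hold.

Sections \ref{sec:jost} and \ref{sec:traj} use nothing else, apart from the fact that $v'$ has finitely many zeros.
On $\R$, \eqref{box1} extends to noninteger $x$, because on each site a solution differs by $O(q)\|w\|$ from the free solution with the same data.

\emph{Spectral representation.}
The essential spectrum of $H$ is $\overline\Sigma$.
Formula \eqref{exp}, for $\chi$ of bounded support, is the Weyl--Titchmarsh eigenfunction expansion; on $\R$ see \cite[Chapter 9]{Teschl}.
In the proof of Proposition \ref{prop:F} take $G(z)=-\im(H-z)^{-1}$ and $f$ of compact support.
Then $G(\lambda+\im s)-G(\lambda-\im s)$ is again $2\pi$ times the Poisson integral of $E$.
The boundary values $G(\lambda\pm\im0)f$ exist for a.e.\ $\lambda$ by the Green function formula, since $\psi_+$ and $\psi_-$ are independent.
The spectral density of $f$ is $\pi^{-1}\Re\langle f,u\rangle$.
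Since $(H-\lambda)u=-\im f$, \eqref{fluxH} gives $2\Re\langle f,u\rangle=|c_+|^2+|c_-|^2$.
For surjectivity take $f=\im(H-\lambda)(\zeta_\pm\psi_\pm)$, where $\zeta_\pm$ is a smooth cutoff to a neighborhood of $\pm\infty$.
These functions are supported in a fixed compact set, and $(c_+,c_-)$ depends continuously on such $f$.
So a countable family of $f$ suffices for all $\lambda$.

\emph{Wave operators.}
Section \ref{sec:main} is unchanged, except that in Step 3 we use $H-\lambda_l$ in place of $U-e^{-\im\lambda_l}$.
The required bound $\sum_l\|Vp_l^0\|^2\lesssim\delta^2\|V\|_{L^2}^2$ follows from \eqref{packet}.

\emph{Dollard's modifier.}
The proof of Theorem \ref{thm:dollard} (i) is unchanged.
For (ii) we take $V$ constant on each site.
Then $T_\lambda(x)=T^0_{\lambda-V(x)}$, so \eqref{Ystep} holds.
The eigenlines of $T_\lambda^0$ are spanned by $(1,e^{\mp\im\xi})^\top$ on $\Z$ and by $(1,\pm\im\xi)^\top$ on $\R$.
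They are not constant, so $\beta\not\equiv0$, and the rest of Section \ref{sec:dollard} applies.
\end{proof}

\end{document}
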